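\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,total={6.6in,9.7in}]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\Hh}{\mathscr H}
\newcommand{\db}{\bar\partial}
\newcommand{\Oo}{\mathcal O}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\im}{im}

\title[The Kobayashi--Hitchin Correspondence Without Integrability]{The Kobayashi--Hitchin Correspondence Without Integrability: Analytic Versus Smooth Data}
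\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We decide whether a stable bundle with a nonintegrable Cauchy--Riemann operator must carry a Hermitian--Einstein metric. For real-analytic bundles over compact almost complex manifolds the answer is yes. For smooth bundles it is no. We construct a bundle of rank two over $\cp^2$ which has no invariant line subbundle on the complement of any closed set of zero length, and is therefore stable, but which admits no Hermitian--Einstein metric. It is destabilised by a $W^{1,2}$ subbundle whose singular set has positive length.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M^{2m},J)$ be a compact connected almost complex manifold with $m\ge2$, and let $g$ be a $J$-Hermitian metric with fundamental form $\Omega$. We write $d^cv:=-dv\circ J$ and assume that $g$ is \emph{Gauduchon}, that is,
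\begin{equation}\label{gauduchon}
\int_M dd^cv\wedge\Omega^{m-1}=0\qquad\forall\,v\in C^\infty(M).
\end{equation}
Let $E\to M$ be a complex vector bundle with a \emph{Cauchy--Riemann operator} $\db_E$, namely a linear map from sections of $E$ to $E$-valued $(0,1)$-forms satisfying the Leibniz rule. Neither $J$ nor $\db_E$ is required to be integrable. Each Hermitian metric $h$ on $E$ determines a unique unitary connection with $(0,1)$-part $\db_E$, whose curvature we denote by $R_h$. The metric is \emph{Hermitian--Einstein} if
\begin{equation}\label{HE}
iR_h\wedge\Omega^{m-1}=c\,\Omega^m\,\mathrm{Id}_E\qquad\text{for some }c\in\mathbb R .
\end{equation}

In the integrable case, the Kobayashi--Hitchin correspondence says that \eqref{HE} is solvable exactly when $E$ is polystable. It is due to Donaldson \cite{Don} and Uhlenbeck--Yau \cite{UY} for K\"ahler metrics, and to Buchdahl \cite{Buc} and Li--Yau \cite{LY} for Gauduchon metrics. The existence proof of Uhlenbeck--Yau has two halves. The first shows that, if \eqref{HE} has no solution, then $E$ has a destabilising subbundle of Sobolev class. The second shows that this subbundle is smooth in real codimension three.

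To be precise, a \emph{weak subbundle} of $E$ is a $W^{1,2}$ section $F$ of a Grassmann bundle of $E$ whose $h$-orthogonal projection $\Pi$ satisfies
\begin{equation}\label{weak}
(1-\Pi)\,\db_E\Pi=0\qquad\text{a.e. on }M .
\end{equation}
For smooth $F$, this means that $F$ is \emph{invariant} under $\db_E$. The degree and the slope of $F$ are defined by
\begin{equation}\label{degree}
\deg F:=\frac1{2\pi}\int_M i\tr\big(\Pi R_h-\partial\Pi\wedge\db\Pi\big)\wedge\Omega^{m-1},
\qquad \mu(F):=\frac{\deg F}{\rk F},
\end{equation}
where $\partial\Pi$ and $\db\Pi$ are the two components of the covariant derivative of $\Pi$. They do not depend on $h$ (Lemma~\ref{independence}). For a Sobolev map or section $F$, we write $\Sing F$ for the closed set of points near which it has no smooth representative. We call a weak subbundle \emph{regular} if $\Sing F$ is countably $(2m-4)$-rectifiable. The bundle $E$ is \emph{stable} if $\mu(F)<\mu(E)$ for every regular weak subbundle with $0<\rk F<\rk E$. It is \emph{polystable} if it is a direct sum of smooth invariant subbundles which are stable and have the same slope.

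When $J$ and $\db_E$ are integrable, all weak subbundles are regular \cite{UY,Shi,Pop}. The proofs rely on theorems about separately meromorphic functions, and hence on holomorphic coordinates and frames.

The nonintegrable problem was formulated by de Bartolomeis--Tian \cite{dBT} in 1996. They test stability on invariant subbundles defined outside closed sets of finite $\Hh^{2m-4}$-measure, and they state that stable bundles are Hermitian--Einstein. They carry out the first half of the Uhlenbeck--Yau argument. For the second half they appeal to a regularity statement, according to which a weakly pseudoholomorphic $W^{1,2}$ map into a tamed target has a singular set of real codimension four. The proofs of such regularity known to us all need a further hypothesis. Wang \cite{Wan} proves partial regularity for stationary maps. Rivi\`ere--Tian \cite{RT} obtain isolated singularities for strongly approximable maps from four-manifolds into projective varieties. The strongest result is the recent theorem of Caniato \cite{Can}, which gives codimension four for projective targets when the domain is real analytic, or when the pullback of the Fubini--Study form is closed. None of these hypotheses is available for the destabilising subbundle of a smooth bundle. In this paper we show that the correspondence holds for real-analytic data and fails for smooth data.

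\subsection{Main results}

We say that $(E,\db_E)$ is \emph{real analytic} if $(M,J)$ and $E$ are real analytic and $\db_E$ has analytic coefficients in analytic trivialisations. The metric $g$ only needs to be smooth.

\begin{theorem}\label{main analytic}
If $(E,\db_E)$ is real analytic, then every weak subbundle of $E$ is regular. Consequently, $E$ admits a Hermitian--Einstein metric if and only if it is polystable.
\end{theorem}

Without analyticity the conclusion is false, even over a K\"ahler surface.

\begin{theorem}\label{main smooth}
Equip $\cp^2$ with its standard complex structure and the Fubini--Study metric. For every sufficiently large integer $p$, the smooth bundle $E=\Oo(p)\oplus\Oo$ carries smooth Cauchy--Riemann operators $\db_E$, arbitrarily $C^\infty$-close to the standard one, with the following properties.
\begin{enumerate}
\item If $S\subset\cp^2$ is closed and $\Hh^1(S)=0$, then $E$ has no smooth invariant line subbundle over $\cp^2\smallsetminus S$. In particular, $E$ is stable.
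\item $E$ admits no Hermitian--Einstein metric.
\end{enumerate}
\end{theorem}

\begin{remark}
By (1), this bundle is stable for every definition in which the test subbundles are smooth outside a closed set of vanishing $\Hh^{2m-3}$-measure. This includes the definition of \cite{dBT}, so the implication stated there does not hold for smooth data. In Theorem~\ref{main analytic}, on the other hand, the singular sets have $\sigma$-finite $\Hh^{2m-4}$-measure. We do not prove that this measure is finite.
\end{remark}

Theorem~\ref{main smooth} comes from a local construction. Let $B:=\{|z_1|\le2,\ |z_2|\le2\}\subset\C^2$.

\begin{theorem}\label{main local}
There exist a measurable function $f$ and smooth $(0,1)$-forms $\alpha,\beta$ on $\C^2$, all supported in $B$, with the following properties.
\begin{enumerate}
\item Outside a compact set of measure zero, $f$ is smooth and
\begin{equation}\label{riccati}
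\db f=\alpha f+\beta .
\end{equation}
\item Almost every complex line $D$ meets this set in finitely many points, and the restriction of $u:=[1:f]$ to $D$ extends smoothly across them.
\item $u\in W^{1,2}_{\mathrm{loc}}(\C^2,\cp^1)$.
\item If $u$ has a continuous representative on the complement of a closed set $S$, then $\Hh^1(S)>0$.
\end{enumerate}
The forms $\alpha,\beta$ can be taken arbitrarily small in $C^\infty$, while the Dirichlet energy of $u$ stays below an absolute constant.
\end{theorem}

As a by-product, we obtain irregular pseudoholomorphic maps.

\begin{corollary}\label{maps}
\begin{enumerate}
\item There is a weakly pseudoholomorphic $W^{1,2}$ map from $\cp^2$ into a closed tamed almost complex $6$-manifold whose singular set has positive $\Hh^1$-measure.
\item There is a weakly pseudoholomorphic $W^{1,2}_{\mathrm{loc}}$ map $v$ from a smooth almost complex $8$-manifold into $\cp^1$ such that $\Hh^5(\Sing v)>0$ and the pullback of the Fubini--Study form is not closed.
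\end{enumerate}
\end{corollary}

Part (1) shows that the regularity statement used in \cite{dBT} fails. Part (2) shows that real analyticity cannot be dropped from \cite[Theorems~1.1 and~1.4]{Can}.

\subsection{Strategy of the proofs}

Theorem~\ref{main analytic} rests on the regularity theorem of \cite{Can}. There, the energy of a map into projective space is written as the average mass of the preimages of hyperplanes. Regularity follows from the pairwise intersections of these preimages, once they are known to have no boundary. For maps into $\cp^1$, almost all preimages have the same boundary. On analytic domains this boundary vanishes, because the map annihilates the Nijenhuis tensor.

A nonintegrable bundle may have no local holomorphic sections, so a weak subbundle need not define a pseudoholomorphic map into a fixed Grassmannian, and it has no hyperplane sections. Both reappear on the frame bundle, where the tautological frame is holomorphic. This reduces Theorem~\ref{main analytic} to \cite{Can} and to the first half of \cite{dBT}.

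The energy bound in Theorem~\ref{main local} resembles the description of the energy above: the energy of $u=[1:f]$ is controlled by the area of a single level, the polar set of $f$. So we look for a solution of \eqref{riccati} whose polar set is bounded and has finite area. Such a set must have a boundary. We start from $f=\varepsilon/z_1$ and cut it off along the circle $\{z_1=0,\ |z_2|=1\}$. Away from the pole the error is small and smooth, and it goes into $\beta$. Near the pole the error can be written as $\alpha f$ with $\alpha$ small, provided that $f$ contains a much larger term with a pole on the same line. We therefore add a rational function which is very large near the circle and very small on the boundary of a thin tube around it. This function has many poles and must be cut off along many new circles, where we repeat the operation. The device of cutting off a term only where the next one dominates goes back to the counterexamples of Pli\'s \cite{Pli} to unique continuation. The iteration also recalls the dipole insertion of Rivi\`ere \cite{Riv}. The process converges because the decay is exponential in the number of poles, whereas the area is linear in it.

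To obtain Theorem~\ref{main smooth}, we view $u$ as a weak subbundle of $\Oo(p)\oplus\Oo$. Averaging degrees over projective lines shows that it is destabilising. We then add a small nilpotent $(0,2)$-curvature on an open set. As in the annihilation lemma \cite[Lemma~6.1]{Can}, this curvature constrains every invariant subbundle, and it leaves our irregular one as the only candidate.

\subsection{Further questions}

The operators of Theorem~\ref{main smooth} are built with cutoff functions. We do not know whether Theorem~\ref{main analytic} extends to quasianalytic coefficients. We also do not know whether a map as in Corollary~\ref{maps}(2) exists on a domain of real dimension four.

\section{Preliminaries}

\subsection{Frames and degrees}\label{frames}

Let $q:=\rk E$. In a trivialisation of $E$ over an open set $U$ we have $\db_E=\db+A$, where $A$ is a matrix of $(0,1)$-forms. Following \cite{dBT}, we give $U\times\mathrm{GL}_q(\C)$ the almost complex structure whose $(1,0)$-forms are spanned by those of $U$ and by the entries of $dG+AG$. Here $G$ is the matrix coordinate. The projection to $U$ is pseudoholomorphic, and
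\begin{equation}\label{frame equation}
\db G=-AG .
\end{equation}
This structure is invariant under right translations, and it descends to each Grassmann bundle $\mathbb G$ of $E$. Weak subbundles are the weakly pseudoholomorphic sections of $\mathbb G$, and the tautological bundle $\mathcal S\to\mathbb G$ is an invariant subbundle of the pullback of $E$.

\begin{lemma}\label{independence}
The degree of a weak subbundle does not depend on $h$.
\end{lemma}
\begin{proof}
The $2$-form $i\tr(\Pi R_h-\partial\Pi\wedge\db\Pi)$ is the pullback under $F$ of $i$ times the curvature of $\det\mathcal S$, for the metric induced by $h$. Changing $h$ changes the latter form by $dd^c\psi$ for some $\psi\in C^\infty(\mathbb G)$. Pullback of smooth $1$-forms by $W^{1,2}$ maps commutes with $d$ in distributions (see \cite[Lemma~2.2]{Can}). Since $F$ is weakly pseudoholomorphic, we get $F^*dd^c\psi=dd^c(\psi\circ F)$. By \eqref{gauduchon} and density, this has zero integral against $\Omega^{m-1}$.
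\end{proof}

Note that $i\tr(\partial\Pi\wedge\db\Pi)\wedge\Omega^{m-1}$ is a positive constant multiple of $|\db\Pi|^2\,\Omega^m$. Since $\Pi$ is self-adjoint, it controls the whole covariant derivative of $\Pi$.

\subsection{Destabilising subbundles}

We call $E$ \emph{simple} if every smooth endomorphism $\phi$ with $\db_E\phi=0$ is a constant multiple of the identity. The next statement is what the continuity method of \cite{dBT} produces before any regularity theory is applied. It extends the corresponding step of \cite{UY,LY}; see also \cite[Chapter~3]{LT}. We use it only for Theorem~\ref{main analytic}.

\begin{theorem}[\cite{dBT}]\label{continuity}
If $E$ is simple and admits no Hermitian--Einstein metric, then it has a weak subbundle $F$ with $0<\rk F<\rk E$ and $\mu(F)\ge\mu(E)$.
\end{theorem}

\begin{lemma}\label{simple}
If $E$ is not simple, then it has a weak subbundle $F$ with $0<\rk F<\rk E$ and $\mu(F)\ge\mu(E)$.
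\end{lemma}
\begin{proof}
Let $\db_E\phi=0$, with $\phi$ not a constant multiple of the identity. The coefficients of its characteristic polynomial are pseudoholomorphic functions, so they are constant by the maximum principle. After subtracting an eigenvalue, we may assume that $\det\phi\equiv0$ and $\phi\not\equiv0$.

For $t>0$, the graph of $t\phi$ is a smooth invariant subbundle of $E\oplus E$ isomorphic to $E$. By Lemma~\ref{independence} it has degree $\deg E$. Thus \eqref{degree} bounds its projection $\Pi_t$ in $W^{1,2}$, uniformly in $t$. As $t\to\infty$, the graphs converge pointwise to $\ker\phi\oplus\im\phi$. Hence $\Pi_t$ converges strongly in $L^2$ and weakly in $W^{1,2}$, and the limit satisfies \eqref{weak}. The traces of the projections onto $\ker\phi$ and $\im\phi$ are integer-valued $W^{1,2}$ functions, so they are constant almost everywhere. Therefore $\ker\phi$ and $\im\phi$ are weak subbundles, with positive ranks adding up to $\rk E$. Lower semicontinuity of the $L^2$ norm gives $\deg\ker\phi+\deg\im\phi\ge\deg E$, so one of them has slope at least $\mu(E)$.
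\end{proof}

\subsection{Averaging over lines}

Let $\lambda$ be the invariant probability measure on the space of projective lines $D\subset\cp^2$. Normalise the Fubini--Study form $\omega$ so that lines have area one. For every integrable $2$-form $\sigma$, Crofton's formula states that
\begin{equation}\label{crofton}
\int\Big(\int_D\sigma\Big)\,d\lambda(D)=\int_{\cp^2}\sigma\wedge\omega .
\end{equation}
For smooth forms this is \cite[Lemma~4.1]{Can} with constant weight. The general case follows by density and Fubini's theorem on the incidence manifold.

The lines meeting a ball of radius $t$ have measure at most $Ct^2$. Hence a set of zero $\Hh^2$-measure is missed by almost every line.

\section{The correspondence for real-analytic bundles}

We recall the regularity theorem that we need.

\begin{theorem}[{\cite[Theorems~1.1 and~1.3]{Can}}]\label{caniato}
Let $Y$ be an almost complex manifold of real dimension $2k\ge4$, and let $v$ be a weakly pseudoholomorphic $W^{1,2}_{\mathrm{loc}}$ map from $Y$ into a projective algebraic variety. Assume that $Y$ is real analytic, or that the pullback of the Fubini--Study form by $v$ is closed in distributions. Then $\Sing v$ is countably $(2k-4)$-rectifiable.
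\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main analytic}]
Let $F$ be a weak subbundle with $0<\rk F<q$.

\step{Step 1: passing to frames.}
Choose an analytic trivialisation over $U$. The manifold $Y:=U\times\mathrm{GL}_q(\C)$ of Subsection~\ref{frames} is then a real-analytic almost complex manifold of real dimension $2m+2q^2$. Define
\[
v(x,G):=G^{-1}F_x\in\mathrm{Gr}(\rk F,\C^q).
\]
This is a smooth function of $(G,F_x)$, so $v\in W^{1,2}_{\mathrm{loc}}$. We claim that $v$ is weakly pseudoholomorphic. Both this condition and \eqref{weak} involve only the first jet of $F$ at a point, so we may compute as if $F$ were smooth. If $s$ is a section of $F$, then \eqref{frame equation} gives
\[
\db(G^{-1}s)=G^{-1}(\db s+As).
\]
By \eqref{weak}, the right-hand side takes values in $G^{-1}F$. This proves the claim.

\step{Step 2: the singular set.}
We have $\Sing v=(\Sing F\cap U)\times\mathrm{GL}_q(\C)$. Indeed, $v$ is smooth wherever $F$ is. Conversely, if $v$ is smooth near a point, then by Fubini's theorem $F=G\,v(\cdot,G)$ almost everywhere for almost every nearby $G$.

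The Grassmannian is a projective variety, so Theorem~\ref{caniato} shows that this product is countably $(2m-4+2q^2)$-rectifiable. Apply the coarea formula on rectifiable sets and Eilenberg's inequality \cite[3.2.22 and 2.10.25]{Fed} to the projection onto $\mathrm{GL}_q(\C)$. Almost every fibre is then countably $(2m-4)$-rectifiable. Each fibre is a copy of $\Sing F\cap U$, so $F$ is regular.

\step{Step 3: the correspondence.}
Suppose that $E$ is polystable, and let $E'$ be one of its stable summands. A weak subbundle of $E'$ is also a weak subbundle of $E$, so it is regular. Thus $E'$ has no proper weak subbundle of slope at least $\mu(E')$. By Lemma~\ref{simple} and Theorem~\ref{continuity}, $E'$ is Hermitian--Einstein. The constant in \eqref{HE} is determined by the slope, so the direct sum of these metrics solves \eqref{HE} on $E$.

Conversely, suppose that $h$ solves \eqref{HE}. Then \eqref{degree} gives $\mu(F)\le\mu(E)$ for every weak subbundle, with equality only if $\Pi$ is parallel. In that case $F$ and $F^\perp$ are smooth invariant Hermitian--Einstein subbundles of slope $\mu(E)$. Induction on the rank shows that $E$ is polystable.
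\end{proof}

\section{A solution with compactly supported poles}

In this section we prove Theorem~\ref{main local}. Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. Set
\[
\rho_n:=e^{-2^n},\qquad K_n:=3^n .
\]
Then $\rho_{n+1}=\rho_n^2$, and
\begin{equation}\label{parameters}
\frac{K_n\rho_n}{\rho_{n-1}}\to0,\qquad\qquad
\sum_n e^{-K_{n-1}}\rho_n^{-j}<\infty\quad\text{for every }j .
\end{equation}
The construction starts at a generation $N$, which we take sufficiently large. The constants $C$ and $C_j$ do not depend on $n$ or $N$.

\subsection{A tree of circles}

By a \emph{circle of generation $n\ge N$} we mean a set
\[
\gamma=\{z=0,\ |w|=r\},\qquad \rho_{n-1}\le r\le2,
\]
where the coordinates $(z,w)$ are obtained from $(z_1,z_2)$ by a translation and possibly an interchange. We write $z_\gamma$ and $r_\gamma$ for $z$ and $r$ when several circles are involved. With $\rho=\rho_n$, $K=K_n$ and $s:=|w|-r$, we define the \emph{tube}, the \emph{core} and the \emph{shell} of $\gamma$ by
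\begin{align*}
U_\gamma&:=\{|z|<5\rho,\ |s|<10\rho\},\\
V_\gamma&:=\{|z|<\rho,\ |s|<4\rho\},\\
W_\gamma&:=U_\gamma\cap\big(\{|z|>2\rho\}\cup\{|s|>7\rho\}\big).
\end{align*}
The core and the shell are disjoint. Put $k:=12K$ and $l:=\lceil Kr/\rho\rceil$, and define
\begin{align*}
H_\gamma&:=\frac{e^{5K}}{z\,\big(1-(z/\rho)^k\big)\big((w/r)^l-(r/w)^l\big)},\\
\Theta_\gamma&:=\chi\Big(\frac{|z|-3\rho}{\rho^2}\Big)\,\chi\Big(\frac{|s|-8\rho}{\rho^2}\Big).
\end{align*}
The cutoff $\Theta_\gamma$ is supported in $U_\gamma$, equals $1$ on $V_\gamma$, and satisfies $|\nabla^j\Theta_\gamma|\le C_j\rho_{n+1}^{-j}$. The function $H_\gamma$ has simple poles along the union $P_\gamma$ of the complex lines
\[
\{z=a\}\quad\text{with }a=0\text{ or }a^k=\rho^k,
\qquad\qquad
\{w=b\}\quad\text{with }b^{2l}=r^{2l}.
\]
We write $\delta_\gamma:=\dist(\cdot,P_\gamma)$.

\begin{lemma}\label{size}
The function $1/(zH_\gamma)$ is holomorphic on $V_\gamma$, and
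\[
\Big|\frac1{zH_\gamma}\Big|\le1\quad\text{on }V_\gamma,
\qquad\qquad
|H_\gamma|\le\frac{e^{-K}}{\delta_\gamma}\quad\text{on }W_\gamma .
\]
\end{lemma}
\begin{proof}
On $U_\gamma$ we have $l\log|w/r|=Ks/\rho+O(K\rho/r)$. By \eqref{parameters}, it follows that
\[
\tfrac12e^{Ks/\rho}\le|w/r|^l\le2e^{Ks/\rho}.
\]
On the core, this gives $|1/(zH_\gamma)|\le e^{-5K}\cdot2\cdot4e^{4K}\le1$.

For the shell, we use that the set $\mu_j$ of $j$th roots of unity satisfies
\begin{equation}\label{roots}
|1-\xi^j|\ge\tfrac15\dist(\xi,\mu_j)\qquad\forall\,\xi\in\C .
\end{equation}
Indeed, after a rotation we have $\xi=te^{i\theta}$ with $|\theta|\le\pi/j$. Then $|1-\xi^j|$ is at least $|1-t|$ and at least $|\theta|/\pi$, while $|1-\xi|\le|1-t|+|\theta|$. Applying \eqref{roots} to $z/\rho$, and to whichever of $w/r$ and $r/w$ lies in the closed unit disc, we obtain
\[
\big|z\big(1-(z/\rho)^k\big)\big|\ge\delta_\gamma/C,
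\qquad
\big|(w/r)^l-(r/w)^l\big|\ge\delta_\gamma/C
\qquad\text{on }U_\gamma .
\]
If $|s|>7\rho$, the second of these two factors is at least $e^{7K}/4$. If $|z|>2\rho$, the first is at least $2^k\rho\ge e^{8K}\rho$. In both cases $|H_\gamma|\le C\rho^{-1}e^{-2K}/\delta_\gamma\le e^{-K}/\delta_\gamma$.
\end{proof}

The \emph{children} of $\gamma$ are the circles along which $\Theta_\gamma$ cuts off the poles of $H_\gamma$, namely
\[
\{z=a,\ |w|=r\pm8\rho\}\qquad\text{and}\qquad\{w=b,\ |z|=3\rho\},
\]
with $a,b$ as above. We regard them as circles of generation $n+1$, with coordinates $(z-a,w)$ and $(w-b,z)$ respectively.

The tree starts from a \emph{root} $o$ of generation $N-1$, for which we set
\[
H_o:=\frac{e^{-K_{N-1}}}{z_1},\qquad
\Theta_o:=\chi\Big(\frac{|z_1|-1}{\rho_N}\Big)\,\chi\Big(\frac{|z_2|-1}{\rho_N}\Big),
\]
together with $z_o:=z_1$, $P_o:=\{z_1=0\}$ and $W_o:=\C^2$. The shell estimate of Lemma~\ref{size} holds for the root as well. Its only child is $\{z_1=0,\ |z_2|=1\}$. Let $\mathcal G_n$ be the set of its descendants of generation $n$. Their radii lie between $\rho_{n-1}$ and $1+8\sum_{i\ge N}\rho_i\le2$, as required.

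\begin{lemma}\label{nesting}
The tubes of the children of $\gamma$ are pairwise disjoint, and their closures lie in $W_\gamma$. Moreover, if $\nu$ is an ancestor of $\gamma$ of generation $i$, then $z_\gamma H_\nu$ is holomorphic on $U_\gamma$ and
\begin{equation}\label{ancestors}
|z_\gamma H_\nu|\le e^{-K_i}\qquad\text{on }U_\gamma .
\end{equation}
\end{lemma}
\begin{proof}
Distinct parallel lines of $P_\gamma$ are at distance at least $\rho/k$. Each child $\gamma'$ is at distance at least $2\rho$ from the lines of $P_\gamma$ orthogonal to its own, and two children on the same line are $16\rho$ apart. On the other hand, $U_{\gamma'}$ lies within $15\rho^2$ of $\gamma'$, and $15\rho^2$ is much smaller than $\rho/k$. This proves the first assertion. It also shows that $\delta_\gamma=|z_{\gamma'}|$ on $U_{\gamma'}$. By Lemma~\ref{size}, $z_{\gamma'}H_\gamma$ is therefore holomorphic on $U_{\gamma'}$ and bounded by $e^{-K}$. The same holds trivially for the root and its child.

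Next, either $z_{\gamma'}=z_\gamma$, or $|z_\gamma|\ge\rho/2\ge|z_{\gamma'}|$ on $U_{\gamma'}$. So $z_{\gamma'}/z_\gamma$ is holomorphic on $U_{\gamma'}$ and bounded by $1$. Multiplying these quotients along the chain of descendants from $\nu$ to $\gamma$ gives \eqref{ancestors}.
\end{proof}

In particular, tubes of the same generation are pairwise disjoint, and all tubes lie in $U_{\gamma}$ for the single circle $\gamma\in\mathcal G_N$. Define
\[
\Lambda:=\bigcap_{n\ge N}\ \bigcup_{\gamma\in\mathcal G_n}\overline{U_\gamma},
\qquad\qquad
Z:=\bigcup_\gamma\,\big(P_\gamma\cap\spt\Theta_\gamma\big),
\]
where the last union runs over the whole tree, including the root.

\begin{lemma}\label{area}
We have $\Hh^2(\Lambda)=0$ and $\Hh^2(Z)\le C$.
\end{lemma}
\begin{proof}
Put $L_n:=\sum_{\gamma\in\mathcal G_n}r_\gamma$. The radii of the children of $\gamma$ add up to
\[
2(k+1)r+6l\rho\le40Kr .
\]
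Thus $L_N=1$ and $L_{n+1}\le40\cdot3^nL_n$, which gives $L_n\le e^{n^2}$. The set $\Lambda$ is covered by $CL_n/\rho_n$ balls of radius $\rho_n$. Since $L_n\rho_n\to0$, we get $\Hh^2(\Lambda)=0$.

The set $P_\gamma\cap\spt\Theta_\gamma$ is contained in $k+1$ annuli of area at most $Cr\rho$ and $2l$ discs of area at most $C\rho^2$. Its area is therefore at most $CKr\rho$. Adding the disc of the root, we find
\[
\Hh^2(Z)\le4\pi+C\sum_n3^ne^{n^2}e^{-2^n}\le C .\qedhere
\]
\end{proof}

\subsection{The equation}

We now define
\[
f:=\sum_\gamma\Theta_\gamma H_\gamma ,
\]
the sum running over the whole tree. It is locally finite outside $\Lambda$. Hence $f$ is supported in $B$ and is smooth outside the compact null set $\Lambda\cup Z$.

\begin{proposition}\label{equation}
There are smooth $(0,1)$-forms $\alpha,\beta$ supported in $B$ such that $\db f=\alpha f+\beta$ outside $\Lambda\cup Z$. They tend to zero in $C^\infty$ as $N\to\infty$.
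\end{proposition}
\begin{proof}
Outside $\Lambda\cup Z$ we have $\db f=\sum_\nu H_\nu\,\db\Theta_\nu$. For $\gamma\in\mathcal G_n$, set
\[
\kappa_\gamma:=\chi\Big(\frac{8|z|}{\rho_n}-3\Big)\,\chi\Big(\frac{|s|}{\rho_n}-2\Big).
\]
This function equals $1$ on $\{|z|\le\rho_n/4,\ |s|\le\rho_n\}$ and is supported in $\{|z|\le\rho_n/2,\ |s|\le3\rho_n\}$. For $\nu$ of generation $n-1$, we split
\begin{equation}\label{splitting}
H_\nu\,\db\Theta_\nu=\beta_\nu+\sum_\gamma\kappa_\gamma H_\nu\,\db\Theta_\nu,
\qquad
\beta_\nu:=\Big(1-\sum_\gamma\kappa_\gamma\Big)H_\nu\,\db\Theta_\nu,
\end{equation}
where $\gamma$ runs over the children of $\nu$.

\step{Step 1: the error away from the poles.}
We claim that $\delta_\nu\ge\rho_n/4$ on $\spt\beta_\nu$. Use the coordinates of $\nu$, and write $\rho=\rho_{n-1}$. A point of $\spt d\Theta_\nu$ satisfies
\[
\big||z|-3\rho\big|\le\rho_n\qquad\text{or}\qquad\big||s|-8\rho\big|\le\rho_n .
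\]
If it lies within $\rho_n/4$ of a line $\{z=a\}$ of $P_\nu$, only the second alternative is possible. If it lies within $\rho_n/4$ of a line $\{w=b\}$, only the first is possible. In either case $\kappa_\gamma=1$ at that point, for a child $\gamma$ on the line in question. The same argument applies to the root, and the claim follows.

The ball of radius $\rho_n/8$ about a point of $\spt\beta_\nu$ lies in $W_\nu$. By Lemma~\ref{size} and Cauchy's estimates, $\beta_\nu$ is smooth and
\begin{equation}\label{beta bound}
|\nabla^j\beta_\nu|\le C_j\,e^{-K_{n-1}}\rho_n^{-j-2}.
\end{equation}

\step{Step 2: the error near the poles.}
Let $\gamma\in\mathcal G_n$ have parent $\nu$, and use the coordinates of $\gamma$. By Lemma~\ref{nesting}, the only terms of $f$ that do not vanish on $V_\gamma$ are those of $\gamma$ and of its ancestors. Since $\Theta_\gamma=1$ on $V_\gamma$, we have there
\[
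f=\frac{1+\phi\,G}{z\,\phi},
\qquad\text{where}\qquad
\phi:=\frac1{zH_\gamma},\qquad
G:=\sum_{\nu'\text{ ancestor of }\gamma}\Theta_{\nu'}\,zH_{\nu'} .
\]
By Lemma~\ref{size}, $\phi$ is holomorphic and $|\phi|\le1$. By \eqref{ancestors}, $G$ is smooth and $|G|\le\sum_{i\ge N-1}e^{-K_i}\le\frac12$. The ball of radius $\rho_n/4$ about a point of $\spt\kappa_\gamma$ lies in $V_\gamma$, and every ancestor satisfies $|\nabla^j\Theta_{\nu'}|\le C_j\rho_n^{-j}$. Cauchy's estimates therefore give, on $\spt\kappa_\gamma$,
\[
|\nabla^j\phi|+|\nabla^jG|\le C_j\rho_n^{-j},
\qquad
|\nabla^j(zH_\nu)|\le C_j\,e^{-K_{n-1}}\rho_n^{-j}.
\]
Define
\[
\alpha_\gamma:=\kappa_\gamma\,\frac{\phi}{1+\phi\,G}\,(zH_\nu)\,\db\Theta_\nu .
\]
Since $|1+\phi G|\ge\frac12$, this form is smooth, and
\begin{equation}\label{alpha bound}
\alpha_\gamma f=\kappa_\gamma H_\nu\,\db\Theta_\nu,
\qquad
|\nabla^j\alpha_\gamma|\le C_j\,e^{-K_{n-1}}\rho_n^{-j-1}.
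\end{equation}

\step{Step 3: summation.}
Within one generation, the forms $\alpha_\gamma$ have disjoint supports, and so do the forms $\beta_\nu$. By \eqref{parameters}, \eqref{beta bound} and \eqref{alpha bound}, the series $\alpha:=\sum\alpha_\gamma$ and $\beta:=\sum\beta_\nu$ converge in $C^j$ for every $j$, and their norms tend to zero as $N\to\infty$. Summing \eqref{splitting} over the tree gives the equation.
\end{proof}

\subsection{The energy and the singular set}

\begin{proof}[Proof of Theorem~\ref{main local}]
Assertion (1) and the smallness of $\alpha,\beta$ are contained in Proposition~\ref{equation}. We take $N$ so large that $|\alpha|,|\beta|\le1$.

\step{Step 1: restriction to lines.}
Call a complex line $D$ \emph{good} if it misses $\Lambda$ and is not contained in any $P_\gamma$. By Lemma~\ref{area}, almost every line is good, and so is almost every line in each of the two coordinate families. A good line meets only finitely many tubes. Hence $Z\cap D$ is finite, and $f|_D$ is smooth elsewhere and grows at most like a pole at these points.

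Choose smooth functions $\psi,\tau$ on $D\cong\C$ with $\db\psi=\alpha|_D$ and $\db\tau=e^{-\psi}\beta|_D$. By \eqref{riccati}, the function $\varphi:=e^{-\psi}f-\tau$ is holomorphic on $D\smallsetminus Z$, and so it is meromorphic on $D$. Thus
\[
f|_D=e^\psi(\varphi+\tau).
\]
It follows that $u|_D$ extends smoothly to $D$, which proves (2). Since $u|_D$ is constant near infinity, it has a degree. Counting the preimages of $[0:1]$, we see that $\deg(u|_D)$ is the number of poles of $\varphi$, with multiplicity.

\step{Step 2: finiteness of the energy.}
Let $D_c:=\{z_2=c\}$ be good. All poles of the functions $\Theta_\gamma H_\gamma$ on $D_c$ are simple, so $\deg(u|_{D_c})\le\#(Z\cap D_c)$. Moreover,
\[
\int_{D_c}\frac{|\partial_{z_1}f|^2-|\partial_{\bar z_1}f|^2}{(1+|f|^2)^2}\,d\Hh^2=\pi\deg(u|_{D_c}).
\]
By \eqref{riccati} we have $|\db f|\le1+|f|$, and $f$ is supported in $B$. Therefore
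\[
\int_{D_c}\frac{|\partial_{z_1}f|^2+|\partial_{\bar z_1}f|^2}{(1+|f|^2)^2}\,d\Hh^2\le\pi\,\#(Z\cap D_c)+C .
\]
The left-hand side is a constant multiple of the Dirichlet energy of $u|_{D_c}$, and it vanishes for $|c|>2$. The integral of $\#(Z\cap D_c)$ over $c\in\C$ is at most $\Hh^2(Z)$. By Lemma~\ref{area}, the derivatives of $u$ in the $z_1$-directions are thus bounded in $L^2(\C^2)$ by an absolute constant. They are weak derivatives, as one sees by embedding $\cp^1$ in $\mathbb R^3$ and integrating by parts on almost every $D_c$. The same argument applies with $z_1$ and $z_2$ interchanged. This proves (3) and the energy bound.

\step{Step 3: the singular set.}
Suppose that $u$ has a continuous representative $\tilde u$ outside a closed set $S$ with $\Hh^1(S)=0$. The image of $S$ under $\operatorname{Im}z_2$ is a null subset of $\mathbb R$. Choose $t\in(0,\frac14)$ outside it. Then $\tilde u$ is continuous on the hyperplane $\{\operatorname{Im}z_2=t\}$, and it equals $[1:0]$ outside $B$. So it gives a homotopy, constant near infinity, between its restrictions to $D_{it}$ and $D_{3+it}$. The second restriction is constant. On the other hand, no tube meets $\{|z_2|<\frac12\}$. In this region $u=[1:\Theta_oH_o]$ is continuous, and its restriction to $D_{it}$ has degree one. This contradiction proves (4).
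\end{proof}

\section{A stable bundle without Hermitian--Einstein metrics}

\subsection{Proof of the counterexample}

\begin{proof}[Proof of Theorem~\ref{main smooth}]
Let $f,\alpha,\beta,u$ be as in Theorem~\ref{main local}, and view $\C^2$ as an affine chart of $\cp^2$. Choose a small smooth $(0,1)$-form $\eta$, compactly supported in $\C^2\smallsetminus B$, with $\db\eta\not\equiv0$. In the standard holomorphic frame of $E=\Oo(p)\oplus\Oo$ over $\C^2$, set
\[
\db_E:=\db+\begin{pmatrix}0&\eta\\-\beta&-\alpha\end{pmatrix}.
\]
The added term has compact support in the chart. So this defines a smooth Cauchy--Riemann operator on $\cp^2$, which is as close to the standard one as we wish.

Let $\mathcal L\subset E$ be spanned by the column vector $(1,f)$ over $\C^2$, and equal to $\Oo(p)$ outside $B$. Since $\eta f=0$, equation \eqref{riccati} says that $\db_E(1,f)=0$. By Theorem~\ref{main local}, $\mathcal L$ is a weak subbundle, and $\mathcal L|_D$ is a smooth invariant subbundle of $E|_D$ for almost every projective line $D$. Every Cauchy--Riemann operator on a Riemann surface is integrable. Thus $E|_D$ is a holomorphic bundle and $\mathcal L|_D$ is a holomorphic subbundle.

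\step{Step 1: there is no Hermitian--Einstein metric.}
Over $B$, the bundle $\mathcal L$ is the pullback by $u$ of the tautological bundle of $\cp^1$. Hence
\[
\deg(\mathcal L|_D)=p-\deg(u|_D)\qquad\text{for a.e. }D .
\]
Let $\omega_1$ be the Fubini--Study form of $\cp^1$, with total area one. By \eqref{crofton},
\[
\int\deg(u|_D)\,d\lambda(D)=\int_{\cp^2}u^*\omega_1\wedge\omega\le C_0,
\]
where $C_0$ is an absolute constant, by the energy bound in Theorem~\ref{main local}. We take $p>2C_0$.

Suppose that $h$ satisfies $iR_h\wedge\omega=c\,\omega^2\,\mathrm{Id}_E$. Taking the trace and integrating gives $2c=2\pi p$. Let $\Pi$ be the $h$-orthogonal projection onto $\mathcal L$. For almost every $D$, the Chern--Weil formula for the holomorphic subbundle $\mathcal L|_D$ gives
\[
2\pi\deg(\mathcal L|_D)\le\int_D i\tr(\Pi R_h).
\]
Averaging over $D$ with \eqref{crofton}, we obtain
\[
2\pi(p-C_0)\le\int_{\cp^2}i\tr(\Pi R_h)\wedge\omega=c=\pi p .
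\]
This contradicts $p>2C_0$ and proves (2).

\step{Step 2: there is no regular subbundle.}
Let $S\subset\cp^2$ be closed with $\Hh^1(S)=0$, and suppose that $F$ is a smooth invariant line subbundle over $\cp^2\smallsetminus S$. The set $O:=\{\db\eta\ne0\}\smallsetminus S$ is open and nonempty, and on it
\[
\db_E^{\,2}=\begin{pmatrix}0&\db\eta\\0&0\end{pmatrix}.
\]
An invariant subbundle is preserved by $\db_E^{\,2}$, and the only line preserved by this nilpotent matrix is the first summand. Thus $F=\Oo(p)=\mathcal L$ on $O$.

Almost every projective line $D$ misses $S$. If such a line meets $O$ and $\mathcal L|_D$ is smooth, then $F|_D$ and $\mathcal L|_D$ are holomorphic line subbundles of $E|_D$ which agree on an open set. They therefore agree on all of $D$. For every point of $\cp^2$, the lines through it which meet $O$ form a nonempty open subset of its pencil. By Fubini's theorem on the incidence manifold, it follows that $F=\mathcal L$ almost everywhere on $\cp^2$. Hence $u$ has a continuous representative outside $S$, contrary to Theorem~\ref{main local}(4).

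Finally, the singular set of a regular weak subbundle over $\cp^2$ is closed and countable. So $E$ has no regular weak subbundle of rank one, and it is stable. This proves (1).
\end{proof}

\subsection{Consequences for pseudoholomorphic maps}

\begin{proof}[Proof of Corollary~\ref{maps}]
The subbundle $\mathcal L$ is a weakly pseudoholomorphic $W^{1,2}$ section of the bundle $\mathbb P(E)$ of lines in $E$. By Theorem~\ref{main local}(4), its singular set has positive $\Hh^1$-measure. If $\db_E$ is close enough to the standard operator, then the almost complex structure of $\mathbb P(E)$ is close to that of the projective manifold $\mathbb P(\Oo(p)\oplus\Oo)$. It is then tamed by a K\"ahler form of the latter. This proves (1).

For (2), equip $Y:=\C^2\times\C\times\C^*$, with coordinates $(z_1,z_2,\zeta,\xi)$, with the smooth almost complex structure whose $(1,0)$-forms are spanned by
\[
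dz_1,\qquad dz_2,\qquad d\zeta-\alpha\zeta-\beta,\qquad d\xi-\alpha\xi .
\]
On $Y$ we have $\db\zeta=\alpha\zeta+\beta$ and $\db\xi=\alpha\xi$. By \eqref{riccati}, it follows that $\db\big((f-\zeta)/\xi\big)=0$ almost everywhere. The map $v:=[\xi:f-\zeta]$ is obtained from $u$ by a M\"obius transformation depending smoothly on $(\zeta,\xi)$. Hence it belongs to $W^{1,2}_{\mathrm{loc}}(Y,\cp^1)$, it is weakly pseudoholomorphic, and
\[
\Sing v=\Sing u\times\C\times\C^* .
\]
Since $\Hh^1(\Sing u)>0$, Eilenberg's inequality gives $\Hh^5(\Sing v)>0$. In particular, $\Sing v$ is not countably $4$-rectifiable. By Theorem~\ref{caniato}, the form $v^*\omega_1$ cannot be closed.
\end{proof}

\end{document}
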